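\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\SM}{S(\mathcal M,\tau)}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\title[Nikishin--Maurey factorisation]
{Nikishin--Maurey factorisation in noncommutative $L_q$, $0\le q<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L51, 46L52, 46A16, 47B47}

\begin{document}

\begin{abstract}
Let $(\cM,\tau)$ be a semifinite von Neumann algebra. We prove Nikishin's
theorem for linear maps with values in the algebra $\SM$ of
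$\tau$-measurable operators. In particular, if $\tau$ is finite and $X$ has
type $p$, then every continuous linear map $T:X\to\SM$ becomes bounded into
$L_{p,\infty}(\cM,\tau)$ after compression by a projection of almost full
trace. The same method gives Maurey's factorisation in $L_q(\cM,\tau)$, with
a single density, for all $0<q<2$. It also gives a Khintchine inequality for
individual singular values, which extends the theorem of Pisier and Ricard
to $q=0$. As an application, when $\tau$ is finite, every continuous
derivation from an arbitrary $C^*$-subalgebra of $\cM$ into $\SM$ is inner.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<p\le2$ and let $(\eps_j)$ be independent random signs. A quasi-normed
space $X$ has \emph{type $p$} with constant $K\ge1$ if
\begin{equation}\label{type}
 \bE\Big\|\sum_j\eps_jx_j\Big\|^p\le K^p\sum_j\|x_j\|^p
\end{equation}
for all finite sequences in $X$. Every normed space has type $1$, and every
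quasi-normed space has some type $p>0$.

Let $\cM$ be a von Neumann algebra with a faithful normal semifinite trace
$\tau$. Its noncommutative $L_0$-space is the algebra $\SM$ of
$\tau$-measurable operators with the measure topology. We write
\[
 n(\lambda;y)=\tau\big(\chi_{(\lambda,\infty)}(|y|)\big),\qquad
 \mu(t;y)=\inf\{\lambda\ge0:n(\lambda;y)\le t\}.
\]
A linear map $T:X\to\SM$ is continuous exactly when for every $t>0$ there is
$\lambda>0$ such that
\begin{equation}\label{hyp}
 n(\lambda;Tx)\le t,\qquad \|x\|\le1 .
\end{equation}

Nikishin's theorem \cite{Nik,Mau} says that, on a probability space, this
qualitative property improves itself: outside a set of arbitrarily small
measure, $T$ satisfies a weak type $p$ inequality. This paper is devoted to
the noncommutative form of that statement.

\begin{question}\label{Q}
Suppose that $\tau(1)<\infty$, that $X$ has type $p$, and that $T:X\to\SM$
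is linear and continuous. Are there projections $e\in\cM$, with $\tau(1-e)$
arbitrarily small, such that $x\mapsto eT(x)e$ is bounded from $X$ into
$L_{p,\infty}(\cM,\tau)$?
\end{question}

The corresponding problem for maps into $L_q(\cM,\tau)$, $q>0$, is the
noncommutative version of Maurey's factorisation theorem \cite{Mau}. Its
study goes back to Pisier \cite{Pis}, who treated preduals of von Neumann
algebras. Operators on Hilbert space were handled for $1\le q<2$ by
Lust-Piquard \cite{LP} and by Lust-Piquard and Xu \cite{LPX}. In the same
range, Junge and Parcet \cite{JP} proved Rosenthal's change of density
theorem (see also \cite{Ran}). These arguments rely on duality. They are
closely tied to the Khintchine inequality
\begin{equation}\label{Kh}
 \inf_{x_j=y_j+z_j}\Big\|\Big(\sum y_j^*y_j\Big)^{1/2}\Big\|_q
 +\Big\|\Big(\sum z_jz_j^*\Big)^{1/2}\Big\|_q
 \le C_q\Big\|\sum\eps_j\otimes x_j\Big\|_q
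\end{equation}
of Lust-Piquard and Pisier \cite{LPP}.

The range $0<q<1$ was reached much later by Pisier and Ricard \cite{PR}.
They proved \eqref{Kh} there, together with a factorisation theorem for
operators from a Hilbert space into $L_q(\cM,\tau)$. Cadilhac \cite{Cad}
extended \eqref{Kh} to interpolation spaces between $L_q$ and $L_2$. All of
these results assume that some power of $|Tx|$, or of the random sum, is
integrable. Condition \eqref{hyp} allows arbitrarily heavy tails. We know of
no earlier answer to Question \ref{Q}, even for Hilbert space $X$, or for
matrix algebras with constants independent of the dimension.

Our main result answers it. Throughout, $C$ denotes an absolute constant,
which may change from line to line.

\begin{theorem}\label{main}
Let $(\cM,\tau)$ be semifinite, let $X$ have type $p\in(0,2]$ with constant
$K$, and let $T:X\to\SM$ be a linear map satisfying \eqref{hyp} for one pair
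$\lambda,t>0$. Then there is a projection $e\in\cM$ with $\tau(1-e)\le Ct$
such that
\[
 n\big(Cu\lambda;\,eT(x)e\big)\le CK^p\,t\,u^{-p},\qquad \|x\|\le1,\ u\ge1 .
\]
\end{theorem}

\begin{corollary}\label{L0}
Question \ref{Q} has an affirmative answer. Moreover, under its assumptions
there are $0\le d\in\SM$ and bounded linear maps
$S_1,S_2:X\to L_{p,\infty}(\cM,\tau)$ such that
\begin{equation}\label{fact}
 T(x)=d\,S_1(x)+S_2(x)\,d,\qquad x\in X.
\end{equation}
If $p=2$, both assertions hold with $L_2$ in place of $L_{2,\infty}$.
\end{corollary}

For $q>0$ we obtain Maurey's theorem for every type, with one density of the
same integrability as in the commutative case.

\begin{theorem}\label{maurey}
Suppose that $0<q<s<p\le2$, or that $0<q<s=p=2$, and let $1/r=1/q-1/s$. Let
$(\cM,\tau)$ be semifinite and let $X$ have type $p$ with constant $K$.
Every bounded linear map $T:X\to L_q(\cM,\tau)$ has the form \eqref{fact},
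with $d\ge0$, $\|d\|_r\le1$ and
$\|S_i:X\to L_s(\cM,\tau)\|\le C_{p,q,s}K\|T\|$.
\end{theorem}

We also show that \eqref{Kh} holds before integration.

\begin{theorem}\label{khin}
Let $(\cM,\tau)$ be semifinite. Every finite sequence $(x_j)$ in $\SM$ has a
decomposition $x_j=y_j+z_j$ such that, for all $t>0$,
\[
 \mu\Big(Ct;\Big(\sum y_j^*y_j\Big)^{1/2}\Big)
 +\mu\Big(Ct;\Big(\sum z_jz_j^*\Big)^{1/2}\Big)
 \le C\mu\Big(t;\sum\eps_j\otimes x_j\Big).
\]
\end{theorem}

This gives \eqref{Kh} with $C_q=C^{1+1/q}$, and its analogue in every
symmetrically quasi-normed space. Unlike those inequalities, it remains
meaningful in $L_0$. Section \ref{sec:app} contains applications to Banach
subspaces of $\SM$, to operators commuting with an ergodic action, and to
derivations. We treat linear maps only, and make no claim about the sublinear
(maximal function) form of Nikishin's theorem.

Our starting point is the work of Huang, Sukochev and Zanin \cite{HSZ}, who
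removed homogeneity from Ricard's H\"older estimates \cite{Ric}. They split a
perturbation into a part of small support and a part of small norm
\cite[Theorem 6.1]{HSZ}. A bounded expression built from the first part is
estimated by the trace of its support, however large that part is
\cite[Lemma 5.6]{HSZ}. The scales are then assembled by a triangular dyadic
decomposition \cite[Lemma 5.3]{HSZ}. We use this scheme rather than their
H\"older inequality itself, because the scheme needs no integrability.

To produce the bounded expressions, we conjugate by the solutions of two
nonlinear equations, \eqref{scale1} and \eqref{scale2}. The first yields a
projection which works on average for finitely many vectors. The second turns
an average of projections into one projection, and so replaces the convexity
that is available for $q\ge1$. Equations of this kind are familiar from Lewis'
change of density \cite{Lew}, operator scaling \cite{Gur} and operator-valued
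free probability \cite{HRS}. We also borrow the comparison of independent and
disjoint sums from \cite{JS}, and the fourth moment method of Paley and
Zygmund (see \cite{HM} for fourth moments in the proof of \eqref{Kh}).

\section{Preliminaries}

We fix the constants $\kappa=2^{-10}$ and $\gamma=2^{-26}$. For operators,
$\|\cdot\|$ is the uniform norm.

\subsection{$\tau$-measurable operators}
We refer to \cite{FK} for the following facts. For $y,y'\in\SM$, $a,b\in\cM$
and $\lambda,\lambda'\ge0$,
\begin{equation}\label{basic}
\begin{gathered}
 n(\lambda+\lambda';y+y')\le n(\lambda;y)+n(\lambda';y'),\\
 n(\|a\|\|b\|\lambda;ayb)\le n(\lambda;y)=n(\lambda;y^*).
\end{gathered}
\end{equation}
In particular, $n(\lambda;\operatorname{Re}y)$ and
$n(\lambda;\operatorname{Im}y)$ are at most $2n(\lambda;y)$. Also,
$n(\mu(t;y);y)\le t$ and $n(\lambda;y)\to0$ as $\lambda\to\infty$. We have
$\|y\|_{p,\infty}^p=\sup_\lambda\lambda^pn(\lambda;y)$ and
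\begin{equation}\label{layer}
 \|y\|_s^s=s\int_0^\infty\lambda^{s-1}n(\lambda;y)\,d\lambda
 \approx_s\sum_{k\in\bZ}2^{ks}n(2^k;y).
\end{equation}

We write $\rk y=n(0;y)$ for the trace of the support of $y$. A series with
$\sum\rk y_k<\infty$ converges in measure. For projections,
$\tau(1-\bigwedge e_k)\le\sum\tau(1-e_k)$. If $(F_k)$ is an increasing
sequence of projections and $P_k=F_k-F_{k-1}$, then
\begin{equation}\label{tri}
 F_kyF_k-F_{k-1}yF_{k-1}=P_kyF_k+F_{k-1}yP_k .
\end{equation}
Random operators are defined on a finite probability space $\Omega$. They
are measured with the trace $\bE\otimes\tau$ on $L_\infty(\Omega)\otimes\cM$.

\subsection{Means}
A \emph{mean} on a set $I$ is a state $\omega$ on $\ell_\infty(I)$, written
as an integral. For $g:I\to[0,\infty]$, put
$\int g\,d\omega=\sup_N\int\min(g,N)\,d\omega$. This extension is monotone
and finitely additive, so
\begin{equation}\label{super}
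 \sum_k\int g_k\,d\omega\le\int\sum_kg_k\,d\omega .
\end{equation}
For a bounded family $(b_i)$ in $\cM$, we define $\int b_i\,d\omega\in\cM$ by
duality with $L_1(\cM,\tau)$. This is a positive $\cM$-bimodule map. The next
lemma is the usual separation argument of factorisation theory.

\begin{lemma}\label{HB}
Let $\mathcal G$ be a family of functions $I\to[0,\infty]$, and let
$A<\infty$. If every finite convex combination of members of $\mathcal G$ has
infimum at most $A$, then there is a mean $\omega$ with
$\int g\,d\omega\le A$ for all $g\in\mathcal G$.
\end{lemma}

\begin{proof}
In real $\ell_\infty(I)$, the convex hull of the functions $\min(g,N)$ is
disjoint from the open convex set $\{h:\inf h>A\}$. Choose a nonzero
functional which is no larger on the first set than on the second. It is
bounded below on the second set, hence positive. Normalise it.
\end{proof}

\subsection{A fixed point lemma}
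The following is a form of Thompson's contraction argument \cite{Tho}.

\begin{lemma}\label{fix}
Let $\Phi$ map $\{b\in\cM:b\ge1\}$ into $\{b\in\cM:0\le b\le R\}$, where
$R<\infty$. Suppose that $\Phi(b')\le c\,\Phi(b)$ whenever $c\ge1$ and
$c^{-1}b\le b'\le cb$. Then the iterates $b_0=1$, $b_{m+1}=1+\Phi(b_m)$
converge in norm to a solution of $b=1+\Phi(b)$.
\end{lemma}

\begin{proof}
If $c^{-1}b\le b'\le cb$, then
\[
 1+\Phi(b')\le1+c\,\Phi(b)\le\frac{1+cR}{1+R}\,(1+\Phi(b)),
\]
and the same holds with $b$ and $b'$ interchanged. By induction,
$c_m^{-1}b_m\le b_{m+1}\le c_mb_m$, where $c_m-1=R\,(R/(1+R))^m$. Hence
$\|b_{m+1}-b_m\|\le(1+R)(c_m-1)$, and the sequence converges. Finally, the
hypothesis with $c=1+\|b-b'\|$ shows that $\Phi$ is norm continuous.
\end{proof}

\section{Perturbations of small support}

The next lemma says that large singular values survive an almost isometric
conjugation. It requires no upper bound on $D$, since the only error term
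containing $D$ is estimated by its support.

\begin{lemma}\label{survive}
Let $Q\in\cM$ be a projection of finite trace, and let $D=QDQ\in\SM$ be
self-adjoint with $|D|\ge Q$. Let $V=VQ$ and $L$ belong to $\cM$. Then
\[
 \tau(Q)\le n(\tfrac14;VDV^*+L)+8\|V^*V-Q\|_2^2+128\|LV\|_2^2 .
\]
\end{lemma}

\begin{proof}
Put $G=V^*V$ and $P=\chi_{[1/2,\infty)}(G)\le Q$. By Chebyshev's inequality,
$\tau(Q-P)\le4\|G-Q\|_2^2$. Let $g(u)=u^{-1}\chi_{[1/2,\infty)}(u)$ and
$U=Vg(G)$. Then $U^*V=P$ and $U^*U=g(G)\le2$. With $W=VDV^*+L$, we get
\[
 D=U^*WU-U^*LU+(D-PDP).
\]
Here $\|U^*LU\|_2^2\le8\|LV\|_2^2$. Also, $D-PDP=(Q-P)D+PD(Q-P)$, so
$\rk(D-PDP)\le2\tau(Q-P)$. By \eqref{basic},
\[
 \tau(Q)=n(\tfrac34;D)\le n(\tfrac12;U^*WU)+n(\tfrac14;U^*LU)+2\tau(Q-P).
\]
The first term is at most $n(\frac14;W)$, and the second is at most
$16\|U^*LU\|_2^2$.
\end{proof}

\begin{corollary}\label{robust}
Let $\omega$ be a mean on $I$, and let $0\le\beta_i\le1$ be elements of $\cM$
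with $\int\beta_i\,d\omega\le\kappa$. Put $\alpha_i=(1-\beta_i)^{1/2}$. If
$w\in\SM$ is self-adjoint, $\lambda>0$ and $n(4\lambda;w)<\infty$, then
\[
 n(4\lambda;w)\le2\int n(\lambda;\alpha_iw\alpha_i)\,d\omega .
\]
\end{corollary}

\begin{proof}
We may take $4\lambda=1$. Put $Q=\chi_{(1,\infty)}(|w|)$ and $w_0=w(1-Q)$.
Apply Lemma \ref{survive} to $D=wQ$, $V=\alpha_iQ$ and
$L=\alpha_iw_0\alpha_i$. Since $V^*V-Q=-Q\beta_iQ$ and
$LV=-\alpha_iw_0\beta_iQ$, it gives
\[
 \tau(Q)\le n(\tfrac14;\alpha_iw\alpha_i)+136\,\tau(Q\beta_i).
\]
Integrate, and note that $136\kappa<1/2$.
\end{proof}

\section{Compressions of random sums and averages of projections}

\subsection{Random sums}
Let $\xi_1,\dots,\xi_m$ be independent symmetric random variables with values
in $\{-1,0,1\}$, and let $\nu_j=\bP(\xi_j\ne0)>0$.

\begin{lemma}\label{four}
Let $l_j\in\cM$ be self-adjoint, $L=\sum\xi_jl_j$ and
$\sigma=\sum\nu_jl_j^2$. Then
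$\bE L^4\le(\max_j\|l_j\|^2+3\|\sigma\|)\,\sigma$.
\end{lemma}

\begin{proof}
We have
\[
 L^2=\sigma+\sum_j(\xi_j^2-\nu_j)l_j^2+\sum_{i<j}\xi_i\xi_j(l_il_j+l_jl_i),
\]
and the scalar coefficients are pairwise orthogonal in $L_2(\Omega)$. Since
$(c+c^*)^2\le2(c^*c+cc^*)$, it follows that
$\bE L^4\le\sigma^2+\sum\nu_jl_j^4+2\sum\nu_jl_j\sigma l_j$.
\end{proof}

\begin{theorem}\label{random}
Let $\lambda,t>0$. Let $y_1,\dots,y_m\in\SM$ be self-adjoint with
$n(\lambda;y_j)<\infty$, and put $Y=\sum\xi_jy_j$. Suppose that an event
$\Omega_0$ satisfies
\[
 \bP(\Omega_0)\ge1-\gamma,\qquad
 \bP(\Omega_0\mid\xi_j\ne0)\ge\tfrac12\ \text{ for all }j,\qquad
 n(\lambda;\chi_{\Omega_0}Y)\le t .
\]
Then there is a projection $e\in\cM$ such that
\begin{equation}\label{r1}
 \tau(1-e)\le Ct,\qquad \sum_j\nu_j\,n(2^8\lambda;ey_je)\le4t .
\end{equation}
If all $\nu_j=1$, then $e$ can be chosen so that also
\begin{equation}\label{r2}
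 \Big\|\sum_j(ey_je)^2\Big\|\le2^7\lambda^2 .
\end{equation}
\end{theorem}

\begin{proof}
By scaling, take $\lambda=2^{-7}$. Choose a projection $e_0$ with
$\tau(1-e_0)\le t$ such that every $e_0y_je_0$ is bounded. Passing to
$e_0\cM e_0$, we may assume that the $y_j$ are bounded.

\emph{Step 1: a change of density.} The map
\[
 \Phi(b)=\kappa^{-1}\sum_j\nu_j\,y_j\,(b+y_jb^{-1}y_j)^{-1}y_j
\]
satisfies the hypotheses of Lemma \ref{fix}. Let $b=1+\Phi(b)$, and put
$a=b^{-1}\le1$ and $w_j=a^{1/2}y_ja^{1/2}$. Note that
$(b+y_jay_j)^{-1}=a^{1/2}(1+w_j^2)^{-1}a^{1/2}$. Multiplying the equation for
$b$ by $a^{1/2}$ on both sides, we obtain
\begin{equation}\label{scale1}
 \sum_j\nu_j\frac{w_j^2}{1+w_j^2}=\kappa(1-a).
\end{equation}
Put $Q_j=\chi_{(1,\infty)}(|w_j|)$ and $l_j=w_j(1-Q_j)$. Then \eqref{scale1}
gives
\begin{equation}\label{two}
 \kappa(1-a)\le\sum_j\nu_j(Q_j+l_j^2)\le2\kappa .
\end{equation}
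Let $W=\sum\xi_jw_j$, $L=\sum\xi_jl_j$ and $h=\sum\nu_j\tau(Q_j)$. By
\eqref{basic}, $h<\infty$ and $n(\lambda;\chi_{\Omega_0}W)\le t$.

\emph{Step 2: the large parts.} We work in
$\mathbb M_m\otimes L_\infty(\Omega)\otimes\cM$, with the trace
$\operatorname{Tr}\otimes\bE\otimes\tau$ and matrix units $e_{ij}$. Put
\[
 Q=\chi_{\Omega_0}\sum_je_{jj}\otimes|\xi_j|Q_j,\qquad
 D=\chi_{\Omega_0}\sum_je_{jj}\otimes\xi_jw_jQ_j,
\]
\[
 V=\chi_{\Omega_0}\sum_je_{1j}\otimes|\xi_j|Q_j,\qquad
 L'=e_{11}\otimes\chi_{\Omega_0}L .
\]
Then $VDV^*+L'=e_{11}\otimes\chi_{\Omega_0}W$, and the trace of $Q$ lies
between $h/2$ and $h$. Independence and the relation $l_jQ_j=0$ yield
\[
 \|V^*V-Q\|_2^2\le\sum_{i\ne j}\nu_i\nu_j\tau(Q_iQ_j),\qquad
 \|L'V\|_2^2\le\sum_{i\ne j}\nu_i\nu_j\tau(l_i^2Q_j).
\]
By \eqref{two}, these two quantities add up to at most $2\kappa h$. Lemma
\ref{survive} gives $h/2\le t+256\kappa h=t+h/4$. Thus $h\le4t$.

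\emph{Step 3: the size of the density.} Since $\rk(W-L)\le h$, the projection
$R=\chi_{\Omega_0}\chi_{(\lambda,\infty)}(|L|)$ has trace at most $5t$. Let
$P\in\cM$ be a projection of finite trace with $P\le\chi_{[0,1/2)}(a)$. By
Lemma \ref{four} and \eqref{two}, $\bE L^4\le1$. Hence
$\|LPL\|_2=\|PL^2P\|_2\le\tau(P)^{1/2}$. The Cauchy--Schwarz inequality now
gives
\begin{align*}
 \|LP\|_2^2&\le\lambda^2\tau(P)+\|RLP\|_2^2
   +\|\chi_{\Omega\setminus\Omega_0}LP\|_2^2\\
 &\le\lambda^2\tau(P)+(5t\,\tau(P))^{1/2}+\gamma^{1/2}\tau(P).
\end{align*}
On the other hand, $\frac\kappa2\tau(P)\le h+\|LP\|_2^2$ by \eqref{two}. As
$\lambda^2+\gamma^{1/2}\le\kappa/4$, we conclude that $\tau(P)\le Ct$. By
semifiniteness, $e=\chi_{[1/2,1]}(a)$ satisfies $\tau(1-e)\le Ct$.

\emph{Step 4: conclusion.} Put $c=ea^{-1/2}$, so that $\|c\|^2\le2$ and
$ey_je=cw_jc$. Then $n(2;ey_je)\le\tau(Q_j)$, and \eqref{r1} follows.

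Suppose that all $\nu_j=1$. Subtract from $e$ the supremum of the range
projections of the operators $cQ_j$, which has trace at most $h$. The
remaining projection $e'$ still satisfies \eqref{r1}, and
$e'y_je'=e'cl_jce'$. Therefore
$\|\sum(e'y_je')^2\|\le\|c\|^4\cdot2\kappa\le2^7\lambda^2$.
\end{proof}

\subsection{Averages of projections}
Let $(e_i)_{i\in I}$ be projections in $\cM$, let $\omega$ be a mean on $I$,
and suppose that $t=\int\tau(1-e_i)\,d\omega<\infty$. In a commutative
algebra one would replace this family by the set where
$\int(1-e_i)\,d\omega\le\kappa$. The following lemma provides a substitute.

\begin{lemma}\label{weights}
There are invertible positive contractions $a_1\ge a_2\ge\cdots$ in $\cM$
such that the positive contractions
$\beta_{i,N}=1-(1+Na_N^{1/2}(1-e_i)a_N^{1/2})^{-1}$ satisfy
\begin{equation}\label{scale2}
 \int\beta_{i,N}\,d\omega=\kappa(1-a_N)
\end{equation}
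and
\begin{equation}\label{dom}
 a_N^{1/2}(1-\beta_{i,N})a_N^{1/2}\le e_i+N^{-1}.
\end{equation}
The strong limit $a=\lim a_N$ satisfies $\tau(1-a)\le t/\kappa$.
\end{lemma}

\begin{proof}
For $b\ge1$ and $h\ge0$, the parallel sum $b:h=b-b(b+h)^{-1}b$ is given by
\[
 \langle(b:h)\zeta,\zeta\rangle
 =\min_\eta\big(\langle b(\zeta-\eta),\zeta-\eta\rangle
   +\langle h\eta,\eta\rangle\big)
\]
(see \cite{AT}, or complete the square). So it is increasing in both
variables, $0\le b:h\le h$, and $(cb):h\le c\,(b:h)$ for $c\ge1$.

Put $h_i=N(1-e_i)$. Lemma \ref{fix} applies to
$\Phi_N(b)=\kappa^{-1}\int(b:h_i)\,d\omega$ and gives a solution of
$b_N=1+\Phi_N(b_N)$. Each iterate increases with $N$, hence so does $b_N$.
Let $a_N=b_N^{-1}$. Since $a_N^{1/2}(b_N:h_i)a_N^{1/2}=\beta_{i,N}$, the
equation for $b_N$ is \eqref{scale2}. The left side of \eqref{dom} equals
$(b_N+h_i)^{-1}$, which is at most $(1+h_i)^{-1}\le e_i+N^{-1}$.

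Finally, however large $N$ is,
\[
 \tau(\beta_{i,N})\le\|\beta_{i,N}\|\,\rk\beta_{i,N}\le\tau(1-e_i).
\]
Pairing \eqref{scale2} with projections of finite trace gives
$\kappa\,\tau(1-a_N)\le t$. The last assertion follows from the normality of
$\tau$.
\end{proof}

\begin{theorem}\label{descent}
There is a projection $f\in\cM$ with $\tau(1-f)\le2t/\kappa$ such that
\begin{equation}\label{d1}
 n(16\lambda;fyf)\le2\int n(\lambda;e_iye_i)\,d\omega
\end{equation}
whenever $y\in\SM$ is self-adjoint, $\lambda>0$ and $n(\lambda;y)<\infty$. If
the last condition holds for all $\lambda>0$, then
\begin{equation}\label{d2}
 \|fyf\|_2^2\le C\int\|e_iye_i\|_2^2\,d\omega .
\end{equation}
\end{theorem}

\begin{proof}
With $a$ from Lemma \ref{weights}, let $f=\chi_{[1/2,1]}(a)$. Then
$\tau(1-f)\le2t/\kappa$. Also $f\le2a_N$, so $\|fa_N^{-1/2}\|^2\le2$ for all
$N$. Fix $N$ and put $c_i=(1-\beta_{i,N})^{1/2}a_N^{1/2}$. By \eqref{scale2}
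and Corollary \ref{robust},
\[
 n(16\lambda;fyf)\le n(8\lambda;a_N^{1/2}ya_N^{1/2})
 \le2\int n(2\lambda;c_iyc_i^*)\,d\omega .
\]
Each $c_i$ is a contraction, and $\|c_i(1-e_i)\|\le N^{-1/2}$ by \eqref{dom}.
Writing $y=e_iye_i+(1-e_i)y+e_iy(1-e_i)$, we obtain
\[
 n(2\lambda;c_iyc_i^*)\le n(\lambda;e_iye_i)+2n(\tfrac12\lambda N^{1/2};y).
\]
The last term does not depend on $i$ and tends to $0$ as $N\to\infty$. This
proves \eqref{d1}. Inequality \eqref{d2} follows by \eqref{layer} and
\eqref{super}.
\end{proof}

\section{Operators with values in $\SM$}\label{sec:L0}

The real and imaginary parts of $T$ are real-linear and satisfy \eqref{hyp}
with $2t$ in place of $t$. If we have a projection for each of them, then by
\eqref{basic} the infimum of the two projections serves for $T$. So, when
constructing projections, we may assume that $T$ is real-linear with
self-adjoint values. Conditioning on $(|\xi_j|)$ in \eqref{type} gives
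\begin{equation}\label{type2}
 \bE\Big\|\sum\xi_jx_j\Big\|^p\le K^p\sum\nu_j\|x_j\|^p .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Define $\rho\in(0,1)$ by $K^p\rho^p=\gamma$. Let $I$ be the set of
projections $e$ with $\tau(1-e)\le Ct$, where $C$ is the constant in
\eqref{r1}. For $0<\|x\|\le\rho$, put
\[
 g_x(e)=\rho^p\|x\|^{-p}\,n(2^8\lambda;eT(x)e),\qquad e\in I.
\]
Consider a convex combination $\sum\theta_jg_{x_j}$ with $\theta_j>0$, and
set $\nu_j=\theta_j\rho^p\|x_j\|^{-p}$. After splitting each term into
several equal terms, we may assume that $\nu_j\le1$. Let $Z=\sum\xi_jx_j$ and
$\Omega_0=\{\|Z\|\le1\}$.

By \eqref{type2}, $\bE\|Z\|^p\le\gamma$. Conditioning on $\xi_j\ne0$ replaces
$\nu_j$ by $1$, so the conditional expectation of $\|Z\|^p$ is at most
$2\gamma$. By \eqref{hyp}, $n(\lambda;\chi_{\Omega_0}TZ)\le t$. Thus Theorem
\ref{random} applies to $y_j=Tx_j$, and it shows that
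$\inf_I\sum\theta_jg_{x_j}\le4t$.

Lemma \ref{HB} provides a mean with $\int g_x\,d\omega\le4t$ for all these
$x$. Theorem \ref{descent} then provides a projection $f$ with
$\tau(1-f)\le Ct$ and
\[
 n(2^{12}\lambda;fT(x)f)\le8t\rho^{-p}\|x\|^p,\qquad \|x\|\le\rho .
\]
For $\rho\le\|x\|\le1$, the same inequality follows from \eqref{hyp}. Apply
it to $x/u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{L0}]
Condition \eqref{hyp} holds with $t$ arbitrarily small, and
$n(\cdot\,;y)\le\tau(1)$. So the first assertion follows from Theorem
\ref{main}.

Let $p=2$, and keep $I$ and $\rho$ as above. Let $\|x_j\|\le1$ and
$\sum\theta_j=1$ with $\theta_j>0$. Apply Theorem \ref{random}, with
$\nu_j=1$, to $y_j=\rho\theta_j^{1/2}Tx_j$ and the event
$\{\|\rho\sum\eps_j\theta_j^{1/2}x_j\|\le1\}$. By \eqref{r2}, some $e\in I$
satisfies
\[
 \sum\theta_j\|eT(x_j)e\|_2^2\le2^7\lambda^2\rho^{-2}\tau(1).
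\]
Lemma \ref{HB} and \eqref{d2} give a projection $f$ with $\tau(1-f)\le Ct$
such that $fT(\cdot)f$ is bounded into $L_2$.

To obtain \eqref{fact}, choose projections $e_k$, $k\ge1$, as in Question
\ref{Q} with $\tau(1-e_k)\le2^{-k}$. Put $F_0=0$,
$F_k=\bigwedge_{l\ge k}e_l$ and $P_k=F_k-F_{k-1}$. If the numbers $c_k>0$
grow fast enough, the series
\[
 S_1(x)=\sum c_k^{-1}P_kT(x)F_k,\qquad S_2(x)=\sum c_k^{-1}F_{k-1}T(x)P_k
\]
define bounded maps into $L_{p,\infty}$, or into $L_2$ when $p=2$. Set
$d=\sum c_kP_k$ and sum \eqref{tri}.
\end{proof}

\begin{remark}
Let $\cM=B(H)$ and let $X$ be normed. Suppose that every $Tx$ with
$\|x\|\le1$ is within $\lambda$ of an operator of rank at most $t$. Theorem
\ref{main} gives a projection of corank at most $Ct$ with
$\|eT(x)e\|\le Ct\lambda\|x\|$. This is a stable form of Flanders' theorem on
spaces of matrices of bounded rank \cite{Fla}. The factor $t$ is needed, as
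the diagonal embedding of $\ell_1$ shows with $\lambda=1/t$. Compression on
both sides is needed too: consider the matrices supported on the first row
and column.
\end{remark}

\section{Factorisation in $L_q$, $0<q<2$, and the Khintchine inequality}

We now use Theorem \ref{random} at all dyadic scales and assemble the results
by \eqref{tri}.

\begin{proof}[Proof of Theorem \ref{maurey}]
Normalise so that $K\|T\|=1$. Implicit constants depend only on $p,q,s$. We
first find projections $(f_k)_{k\in\bZ}$ such that
\begin{equation}\label{multi}
 \sum_k2^{kq}\tau(1-f_k)\lesssim1,\qquad
 \sum_k2^{k(q-s)}\|f_kT(x)f_k\|_s^s\lesssim\|x\|^s .
\end{equation}
As in Section \ref{sec:L0}, we may assume for this purpose that $T$ has
self-adjoint values. Let $I$ be the set of all sequences
$\mathbf e=(e_k)_{k\in\bZ}$ of projections.

\emph{Case $s<p$.} For $x\ne0$, put
\[
 g_x(\mathbf e)=\sum_k2^{kq}
 \Big(\tau(1-e_k)+\|x\|^{-p}n(2^{k+8};e_kT(x)e_k)\Big).
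\]
Given a convex combination $\sum\theta_jg_{x_j}$, let
$\nu_j=\theta_j\|x_j\|^{-p}$. As before, we may assume $0<\nu_j\le1$. By
\eqref{type2}, $Y=\sum\xi_jTx_j$ satisfies $\|Y\|_q\lesssim1$. For each $k$,
apply Theorem \ref{random} with $\Omega_0=\Omega$, $\lambda=2^k$ and
\begin{equation}\label{tk}
 t=t_k=n(2^k;Y)+2^{-kq-|k|}.
\end{equation}
Since $\sum2^{kq}t_k\lesssim1$, we get $\inf_I\sum\theta_jg_{x_j}\lesssim1$.

Take a mean from Lemma \ref{HB}, and apply Theorem \ref{descent} to each
coordinate $e_k$. By \eqref{super}, the resulting projections $f_k$ satisfy
the first inequality in \eqref{multi}, and
\[
 \sum_k2^{kq}n(2^{k+12};f_kT(x)f_k)\lesssim\|x\|^p,\qquad x\in X .
\]
Fix $\|x\|=1$ and put $H(u)=\sum_k2^{kq}n(u2^k;f_kT(x)f_k)$. The last
inequality, applied to multiples of $x$, gives $H(u)\lesssim u^{-p}$. By
\eqref{layer}, we also have $H(u)\lesssim u^{-q}$. The second sum in
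\eqref{multi} equals $s\int_0^\infty u^{s-1}H(u)\,du$, which is bounded
because $q<s<p$.

\emph{Case $s=p=2$.} For $\|x\|=1$, put
\[
 g_x(\mathbf e)=\sum_k2^{kq}\Big(\tau(1-e_k)+4^{-k}\|e_kT(x)e_k\|_2^2\Big).
\]
Given a convex combination, let $Y=\sum\eps_j\theta_j^{1/2}Tx_j$, so that
$\|Y\|_q\lesssim1$. Choose $e_k$ satisfying \eqref{r1} and \eqref{r2}, with
$\lambda=2^k$ and $t$ as in \eqref{tk}. The operator $Z_k=e_kYe_k$ is bounded
and lies in $L_q$, hence in $L_2$. By Lemma \ref{four},
$\|Z_k\|_4^4\le2^{2k+9}\|Z_k\|_2^2$. The scalar inequality
$u^2\le\min(|u|,A)^2+u^4/A^2$, with $A=2^{k+5}$, therefore gives
\[
 \sum_j\theta_j\|e_kT(x_j)e_k\|_2^2=\|Z_k\|_2^2
 \le2\|\min(|Y|,2^{k+5})\|_2^2 .
\]
Since $\sum_k2^{k(q-2)}\min(u,2^{k+5})^2\lesssim u^q$ for $u\ge0$, we again
have $\inf_I\sum\theta_jg_{x_j}\lesssim1$. Now \eqref{multi} follows from
Lemma \ref{HB}, Theorem \ref{descent} and \eqref{super}.

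\emph{The factorisation.} Let $F_k=\bigwedge_{l\ge k}f_l$ and
$P_k=F_k-F_{k-1}$. Summing a geometric series shows that \eqref{multi} holds
for $(F_k)$ as well. Define $d=\sum_k2^{kq/r}P_k$ and
\[
 S_1(x)=\sum_k2^{-kq/r}P_kT(x)F_k,\qquad
 S_2(x)=\sum_k2^{-kq/r}F_{k-1}T(x)P_k .
\]
Then $\|d\|_r^r\le\sum2^{kq}\tau(1-F_{k-1})\lesssim1$. For any operators
$A_k$ we have $|\sum P_kA_k|^2=\sum|P_kA_k|^2$. As $s/2\le1$, this implies
$\|\sum P_kA_k\|_s^s\le\sum\|A_k\|_s^s$. Since $sq/r=s-q$, it follows from
\eqref{multi} that $\|S_1\|\lesssim1$. Taking adjoints gives
$\|S_2\|\lesssim1$.

By \eqref{tri}, $dS_1(x)+S_2(x)d$ is the limit in measure of
$F_NT(x)F_N-F_{-N}T(x)F_{-N}$. By \eqref{multi}, $\tau(1-F_N)\to0$ and
$\|F_{-N}T(x)F_{-N}\|_s\to0$, so this limit is $T(x)$. It remains to rescale
$d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{khin}]
Let $Y=\sum\eps_j\otimes x_j$, and write
\[
 \|(u_j)\|_{RC}=\max\Big\{\Big\|\sum u_j^*u_j\Big\|^{1/2},
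 \Big\|\sum u_ju_j^*\Big\|^{1/2}\Big\}.
\]
We claim that for each $t>0$ there is a projection $e_t$ with
\begin{equation}\label{onescale}
 \tau(1-e_t)\le Ct,\qquad \|(e_tx_je_t)\|_{RC}\le C\mu(t;Y).
\end{equation}
Since $\mu(2t;\operatorname{Re}Y)$ and $\mu(2t;\operatorname{Im}Y)$ are at
most $\mu(t;Y)$, it suffices to treat self-adjoint $x_j$. Changing the sign
of $\eps_j$ and subtracting shows that $n(\lambda;x_j)\le2n(\lambda;Y)$. If
$\mu(t;Y)>0$, the claim is therefore \eqref{r2} with $\lambda=\mu(t;Y)$. If
$\mu(t;Y)=0$, take the projections given by \eqref{r2} for $\lambda=1/i$,
$i\in\mathbb N$. Theorem \ref{descent}, with $\omega$ the limit along a free
ultrafilter, then gives a projection $f$ with $\tau(1-f)\le Ct$ and
$fx_jf=0$ for all $j$.

For $k\in\bZ$ put $E_k=\bigwedge_{l\le k}e_{2^l}$, so that
$\tau(1-E_k)\le C2^k$. For $m\in\bZ$, let $F_m=E_k$, where $k$ is the least
integer with $\mu(2^k;Y)\le2^m$. If no integer has this property, let
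$F_m=0$. If every integer has it, let $F_m=1$; in that case
$\|(x_j)\|_{RC}\le\|Y\|\le2^m$. The projections $F_m$ increase,
$\tau(1-F_m)\to0$ as $m\to\infty$, and
\[
 \|(F_mx_jF_m)\|_{RC}\le C2^m .
\]
With $P_m=F_m-F_{m-1}$, define
\[
 y_j=\sum_mF_{m-1}x_jP_m,\qquad z_j=\sum_mP_mx_jF_m .
\]
These series converge in norm at $-\infty$ and in measure at $+\infty$. By
\eqref{tri}, $x_j=y_j+z_j$. Only terms of index at most $m$ contribute to
$y_jF_m$ and to $F_mz_j$. Hence
\[
 \Big\|\Big(\sum y_j^*y_j\Big)^{1/2}F_m\Big\|
 +\Big\|\Big(\sum z_jz_j^*\Big)^{1/2}F_m\Big\|\le C2^m .
\]
Given $t>0$, choose $k$ with $t\le2^k<2t$. For every $m$ with
$2^m\ge\mu(t;Y)$, we have $F_m\ge E_k$, and so $\tau(1-F_m)\le Ct$. Taking
the infimum over these $m$ completes the proof.
\end{proof}

\begin{remark}
If $\tau(1)=1$, Chebyshev's inequality gives, for any decomposition,
\[
 \mu(4t;Y)\le t^{-1/2}\Big[\mu\Big(t;\Big(\sum y_j^*y_j\Big)^{1/2}\Big)
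 +\mu\Big(t;\Big(\sum z_jz_j^*\Big)^{1/2}\Big)\Big].
\]
Thus Theorem \ref{khin} characterises the families of Rademacher sums that
are bounded in measure.
\end{remark}

\section{Applications}\label{sec:app}

In this section $\tau(1)=1$.

\subsection{Subspaces of $\SM$}

\begin{corollary}
A quasi-Banach space of type $p$ which is isomorphic to a subspace of $\SM$
is isomorphic to a subspace of $L_s(\cM,\tau)$ for every $0<s<p$. If $p=2$,
it is isomorphic to a Hilbert space. In particular, every Banach subspace of
$\SM$ embeds into $L_s(\cM,\tau)$ for all $0<s<1$.
\end{corollary}

\begin{proof}
Factor the embedding $T$ as in \eqref{fact}, and let $b=(1+d)^{-1}$. The map
$x\mapsto bT(x)b$ is bounded into $L_s$, and into $L_2$ if $p=2$. If
$bT(x_k)b\to0$, then $Tx_k\to0$ in measure, and so $x_k\to0$.
\end{proof}

\subsection{Automatic weak type estimates}
Let a group $G$ act on $\cM$ by trace preserving automorphisms. Let $\cE$ be
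the trace preserving conditional expectation onto the fixed point algebra. By
the mean ergodic theorem of Alaoglu and Birkhoff, $\cE$ is a strong limit on
$L_2$ of convex combinations of these automorphisms. Hence there is a mean
$\omega$ on $G$ with
\begin{equation}\label{erg}
 \int g(y)\,d\omega=\cE(y),\qquad y\in\cM .
\end{equation}
The following is the linear case of Stein's principle \cite{Ste}.

\begin{corollary}
Suppose that the fixed point algebra is $\mathbb C1$. Let $X$ have type $p$,
and let $T:X\to\SM$ be a continuous linear map such that the image of the
unit ball is $G$-invariant. Then $T$ is bounded into
$L_{p,\infty}(\cM,\tau)$.
\end{corollary}

\begin{proof}
Choose $e$ as in Question \ref{Q} with $\tau(1-e)\le\kappa$. By \eqref{erg},
Corollary \ref{robust} applies to $\beta_g=g(1-e)$. Let $y$ be the real or
imaginary part of $Tx$, where $\|x\|\le1$. Then
\[
 n(4\lambda;y)\le2\sup_{g\in G}n(\lambda;e\,g^{-1}(y)\,e).
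\]
By invariance, the right side is at most a fixed multiple of $\lambda^{-p}$.
\end{proof}

\subsection{Derivations}
For derivations defined on the whole of $\cM$, see \cite{BCS}. For
subalgebras, innerness is known when the values lie in a predual \cite{BGM},
or in a Banach symmetric space with the Levi property \cite{HS}. Popa and
Vaes \cite{PV} proved a result in the measure topology for a different
bimodule, the one arising in $L^2$-cohomology. The next theorem allows any
subalgebra and assumes no integrability.

\begin{theorem}
Let $\cA$ be a $C^*$-subalgebra of $\cM$. Every derivation
$\delta:\cA\to\SM$ which is continuous from the norm topology to the measure
topology has the form $\delta(x)=cx-xc$ with $c\in\SM$.
\end{theorem}

We use one further result, due to Bowen, Hayes and Lin \cite{BHL}. The
positive invertible affiliated operators $P$ with $\log P\in L_2$ form a
complete CAT(0) space for the metric $\|\log(P^{-1/2}P'P^{-1/2})\|_2$. The
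invertible affiliated operators $g$ with $\log|g|\in L_2$ act on it by the
isometries $P\mapsto gPg^*$. Recall also that a group of isometries of a
complete CAT(0) space with a bounded orbit has a fixed point
\cite[II.2.8]{BH}.

\begin{proof}
Adjoining $1$ with $\delta(1)=0$, we may assume that $1\in\cA$. Let the
unitary group of $\cA$ act on $\cM$ by conjugation, and let $\cE$ and
$\omega$ be as in \eqref{erg}. The range of $\cE$ is $\cA'\cap\cM$.

\emph{Step 1: $\delta$ is inner if it is bounded into $L_q$ for some $q>0$.}
The formula
\[
 \pi(u)=\begin{pmatrix}u&\delta(u)\\0&u\end{pmatrix}
\]
defines a homomorphism on the unitary group of $\cA$. Both $\pi(u)$ and
$\pi(u)^{-1}=\pi(u^*)$ are bounded in $L_q(\mathbb M_2\otimes\cM)$, so
$\log|\pi(u)|$ is bounded in $L_2$. Hence there is a positive invertible
$P=(P_{ij})$ with $\pi(u)P\pi(u)^*=P$ for all $u$. Comparing entries gives
\[
 uP_{22}=P_{22}u,\qquad \delta(u)P_{22}=P_{12}u-uP_{12}.
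\]
The entry $P_{22}$ has full support, so it is invertible in $\SM$. Take
$c=P_{12}P_{22}^{-1}$.

\emph{Step 2: $\delta$ is inner if $\alpha\delta(\cdot)\alpha$ is bounded
into $L_{1/2}$ for some $0\le\alpha\le1$ with $\cE\alpha\ge1/2$.} Implicit
constants in this step depend on that bound. For $k\ge1$, choose a convex
combination of conjugates of $\alpha$ within $2^{-k/2}$ of $\cE\alpha$ in
$L_2$, and sample $2^k$ of its terms independently. Computing the variance
shows that there are unitaries $u_{ki}\in\cA$ with
\[
 h_k=2^{-k}\sum_{i=1}^{2^k}u_{ki}\alpha u_{ki}^*,\qquad
 \|h_k-\cE\alpha\|_2^2\le2^{1-k}.
\]
For $R_k=\chi_{[0,1/4)}(h_k)$ we have
$\tau(R_k)/4\le\tau(R_k(\cE\alpha-h_k))$, whence $\tau(R_k)\le2^{5-k}$. Put
$F_0=0$, $F_k=\bigwedge_{l\ge k}(1-R_l)$ and $P_k=F_k-F_{k-1}$. Since
$P_k\le1-R_k$, there is $g_k=P_kg_k\in\cM$ with $g_kh_k=P_k$ and
$\|g_k\|\le4$.

Expanding $\delta(u_{ki}^*xu_{lj})$ by the Leibniz rule gives
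\[
 h_k\delta(x)h_l+v_kxh_l+h_kxv_l'
 =2^{-k-l}\sum_{i,j}u_{ki}\,\alpha\,\delta(u_{ki}^*xu_{lj})\,\alpha\,u_{lj}^*
 =:B_{kl}(x),
\]
where $v_k=2^{-k}\sum_iu_{ki}\alpha\delta(u_{ki}^*)$ and
$v_l'=2^{-l}\sum_j\delta(u_{lj})\alpha u_{lj}^*$. For $\|x\|\le1$, the
$\frac12$-triangle inequality gives
$\|B_{kl}(x)\|_{1/2}^{1/2}\lesssim2^{(k+l)/2}$.

The series $v=\sum g_kv_k$ and $v'=\sum v_l'g_l^*$ converge in measure,
because $\sum\rk g_k\le1$. The map $B(x)=\delta(x)+vx+xv'$ satisfies
$P_kB(x)P_l=g_kB_{kl}(x)g_l^*$. For $\|x\|\le1$, it follows that
$\|F_kB(x)F_k\|_{1/2}^{1/2}\lesssim2^k$, and so
\[
 n(16^k;B(x))\le2\tau(1-F_k)+4^{-k}\|F_kB(x)F_k\|_{1/2}^{1/2}\lesssim2^{-k}.
\]
Thus $B$ is bounded into $L_{1/5}$. So is the derivation
$x\mapsto\delta(x)+vx-xv=B(x)-xB(1)$, and Step 1 applies.

\emph{Step 3: large corners of $\delta$ are inner.} Let $\eta>0$. By
Corollary \ref{L0} with $p=1$, there is a projection $e$ with
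$\tau(1-e)\le\eta$ such that $e\delta(\cdot)e$ is bounded into $L_{1/2}$.
Apply Lemma \ref{weights} to the family $e_u=ueu^*$ and the mean $\omega$.
For $b\in\cA'\cap\cM$ we have $\Phi_N(b)=\kappa^{-1}\cE(b:N(1-e))$. Hence the
iterates, and with them $a_N$ and $a$, lie in $\cA'\cap\cM$. Consequently
$\beta_{u,N}=u\beta_{1,N}u^*$ and $\cE\beta_{1,N}\le\kappa$.

Let $\alpha$ be a weak$^*$ cluster point of $1-\beta_{1,N}$. Then
$\cE\alpha\ge1-\kappa$, and $a^{1/2}\alpha a^{1/2}\le e$ by \eqref{dom}. The
latter inequality implies $\alpha a^{1/2}=\alpha a^{1/2}e$. So the derivation
$a^{1/2}\delta(\cdot)a^{1/2}$ satisfies the hypothesis of Step 2 and is
inner. Let $z=\chi_{[1/2,1]}(a)$. Multiplying on both sides by
$za^{-1/2}\in\cA'\cap\cM$, we see that $z\delta(\cdot)z$ is inner. Moreover,
$\tau(1-z)\le2\eta/\kappa$.

\emph{Step 4: passage to the limit.} Take $\eta=2^{-k}$ and pass to infima of
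tails. We obtain projections $z_k\uparrow1$ in $\cA'\cap\cM$ and elements
$c_k=z_kc_kz_k$ with $z_k\delta(x)z_k=c_kx-xc_k$. Put $z_0=0$. The series
\[
 c=\sum_{k\ge1}(c_k-z_{k-1}c_kz_{k-1})
\]
converges in measure, since the support of its $k$-th term has trace at most
$2\tau(z_k-z_{k-1})$. Its $k$-th partial sum implements
$z_k\delta(\cdot)z_k$. Therefore $c$ implements $\delta$.
\end{proof}

\end{document}
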